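# The Bethe–Sommerfeld conjecture fails on smooth periodic manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $d\ge2$ we construct $C^\infty$ periodic Riemannian manifolds whose Laplacian has infinitely many spectral gaps. This disproves the generalized Bethe–Sommerfeld conjecture. We also prove two results on $\mathbb R^2$. The number of gaps is finite for every smooth periodic metric close to a flat one, and it can be infinite for Hölder continuous coefficients.

## 1. Introduction

The Bethe–Sommerfeld conjecture predicts that a periodic operator in dimension at least two has only finitely many spectral gaps. Parnovski [Pa] proved it for $-\Delta+V$ on $\mathbb R^d$ with smooth $V$. Parnovski and Sobolev [PS] extended this to a wide class of lower-order perturbations. For variable leading coefficients the best previous results are as follows.

* **Periodic manifolds.** Post [Po] stated the *generalized Bethe–Sommerfeld conjecture*: the Laplacian of a periodic manifold of dimension $d\ge2$ has finitely many gaps. The question is raised again by Lledó–Post [LP] and Schoen–Tran [ST]. The constructions of [Gr, Po, LP, Kh, ST] give at least any prescribed *finite* number of gaps, with a metric depending on that number. Lott's surface with infinitely many gaps [Lo] has finite area and is not periodic.
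* **The plane.** Vorobets [Vo] proved finiteness for $-\epsilon^{-1}\Delta$ with separable $\epsilon=\epsilon_1(x_1)+\epsilon_2(x_2)$. Ammari, Gao and Qiu [AGQ] recently constructed bounded *measurable* periodic $A$ for which $-\operatorname{div}A\nabla$ has infinitely many gaps. They conjecture that this is impossible for continuous $A$.

Our main result is the following.

**Theorem 1.** *Let $M$ be a closed connected manifold of dimension $d\ge2$, and let $\Sigma_1,\dots,\Sigma_m$ be disjoint two-sided embedded copies of $S^{d-1}$. There are a $C^\infty$ metric $g$ on $M$ and numbers $\lambda_j\to\infty$ with the following property. On every Riemannian covering of $(M,g)$ that is trivial over $M\setminus\bigcup\Sigma_i$, no $\lambda_j$ lies in the spectrum of the Laplacian.*

Since the spectrum is unbounded, it has infinitely many gaps. Given an infinite group $\Gamma$ with $m$ generators, take $M=\#^m(S^1\times S^{d-1})$, cut the handles, and glue copies along the Cayley graph. Thus **the generalized conjecture fails in every dimension $d\ge2$ and for every finitely generated infinite period group**, including $\mathbb Z^d$.

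The proof also gives a Euclidean example.

**Corollary 2.** *There are a domain $\Omega\subset\mathbb R^2$, the complement of a $\mathbb Z^2$-periodic array of disjoint smooth convex obstacles, and a positive periodic $\epsilon\in C^\infty(\overline\Omega)$ such that $-\epsilon^{-1}\Delta$ with Dirichlet conditions has infinitely many gaps. The same statement holds for Neumann conditions.*

Next consider $H=-\epsilon^{-1}\operatorname{div}A\nabla+V_0$ on $\mathbb R^2$. The coefficients are smooth, real and periodic, with $\epsilon>0$ and $A=A^T>0$. The associated metric is $g=\epsilon A^{-1}$.

**Theorem 3.** *Suppose that, in some smooth global coordinates, the periods act as translations by a lattice $\Gamma$ and*
$$g=dx_1^2+G(x)^{-1}dx_2^2,\qquad |\theta_1|\ge c|\theta|^{-\nu}\quad(\theta\in\Gamma^*\setminus0)\tag{G}$$
*for some $c,\nu>0$. Then the spectrum of $H$ contains a half-line. Condition (G) holds for all $g$ in a $C^\infty$-neighbourhood of any flat metric.*

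To my knowledge, this is the first finiteness theorem for an open set of leading coefficients. The last result disproves the planar conjecture of [AGQ].

**Theorem 4.** *For each $0<\alpha<1/2$ there is a positive $1$-periodic $a\in C^\alpha(\mathbb R)$ such that, for $A=\operatorname{diag}(a(x_1),a(x_2))$, the spectrum of $-\operatorname{div}A\nabla$ in $[0,\lambda]$ has measure $O(\sqrt\lambda)$. In particular it has infinitely many gaps.*

The case of arbitrary smooth periodic coefficients on all of $\mathbb R^d$ is not settled here.

**Method.** The following principle is used by Morozov, Parnovski and Shterenberg [MPS] to expand the density of states. One works at one high energy scale at a time, eliminates the non-resonant harmonics, and is left with finite resonant blocks. For Theorem 3 we apply their gauge transform to a perturbation of full order, in a thin strip of momentum space.

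The proof of Theorem 1 resembles the principle in reverse. The resonant block is an eigenspace of a round sphere. We design a tiny perturbation that couples selected vectors of this block only to the propagating modes and to strongly non-resonant harmonics. Eliminating the latter leaves an almost exact Dirichlet condition on the propagating modes.

Total reflection by a resonator is familiar in physics as a Fano resonance, and gaps created by resonators appear in [SA]. Gaps are also added inductively in [AGQ], by perturbations that are small in $L^1$. Ours are small in $C^\infty$.

Notation is local to each section.

## 2. Proof of Theorem 1

### 2.1. Reduction to one step

Write $S=S^{d-1}$, and let $\mathcal H_k$ be the real spherical harmonics of degree $k$ on $S$. Put
$$r_0=\frac1{10d},\qquad \varepsilon=\frac{1-\cos(r_0/2)}8 .$$
Fix $1<T_1<T<\pi/2$ with $\cos T_1\le\varepsilon/2$. The *zone* is
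$$Z=[-T,T]\times S,\qquad dx^2+\cos^2x\,g_S ,$$
a subset of the round sphere $S^d$.

Choose a metric $g_0$ on $M$ in which the $\Sigma_i$ have disjoint collars isometric to $Z$, with $\Sigma_i=\{x=0\}$. All constructions are made identically in every zone. A condition $|x|\ge b$ is understood to include the points outside the zones. Write $\Delta=\Delta_{g_0}$.

We use metrics $ng_0$ with $n$ smooth and $1/2<n<2$. With $\psi=n^{(d-2)/4}$,
$$(-\Delta_{ng_0}-\lambda)(u/\psi)=(n\psi)^{-1}L_nu,\qquad L_n=-\Delta+\frac{\Delta\psi}{\psi}-\lambda n .$$
Call $n$ *$r$-admissible* if $n=1$ for $|x|\le r$ and $n$ depends only on $x$ for $-T\le x\le0$.

A tuple $U=(U_1,\dots,U_m)$ of unitary matrices of equal size defines a *twisted Laplacian*. It acts on vector-valued functions with transition matrix $U_i$ across $\Sigma_i$. Call an interval *free for $n$* if it contains no eigenvalue of any twisted Laplacian of $ng_0$, of any size.

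**Proposition 5.** *Let $r_0/2<r'<r\le r_0$, let $n$ be $r$-admissible, and let $\sigma\in\mathbb N$. For all large integers $l$ there is an $r'$-admissible $n'$ with $\|n'-n\|_{C^\sigma}=O(l^{-2})$ such that an open interval containing $\lambda=l(l+d-1)$ is free for $n'$.*

*Deduction of Theorem 1.* By min–max, if $|\log(n'/n)|\le t$, then all twisted eigenvalues change by factors between $e^{-dt}$ and $e^{dt}$. So a compact subinterval of an open free interval stays free under small uniform changes of $n$.

Start with $n=1$. Apply the proposition repeatedly, with decreasing $r_j>r_0/2$, with $\sigma=j$, and with $l_j$ growing sufficiently fast. The factors converge in $C^\infty$ to a positive $n_\infty$ for which some intervals $[\lambda_j-e_j,\lambda_j+e_j]$, $e_j>0$, are all free. Put $g=n_\infty g_0$.

A covering as in the theorem is described by $m$ permutations of its set of sheets. A compactly supported smooth function $u$ meets only finitely many sheets. Partial permutations of a finite set extend to permutations, so a neighbourhood of $\operatorname{supp}u$ embeds isometrically in a finite covering of the same type. The Laplacian there is a twisted Laplacian. Hence $\|(-\Delta_g-\lambda_j)u\|\ge e_j\|u\|$. Such functions $u$ form a core, which proves the theorem. ∎

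### 2.2. The perturbation

We now prove Proposition 5. Throughout, $l$ is large, and constants $c,C>0$ are independent of $l$. We write $X\lesssim Y$ if $X\le l^{C_d}Y$ for all large $l$, **where the exponent $C_d$ depends only on $d$**. The threshold for $l$ may depend on all fixed parameters.

Put
$$h=\frac1l,\quad x_0=\frac{r+r'}2,\quad\delta=\frac{r-r'}{10},\quad k_0=\lfloor\varepsilon l\rfloor,\quad q=l-k_0,$$
$$K=l^{4N},\qquad\tau=K^{-4d},\qquad\eta=l^{-a},\qquad\mu=\eta\, l^{-N}.$$
The integer $N$ will depend only on $d$. After $N$ we choose $a$, then an integer $p$, and finally $l$.

**Lemma 6 (division).** *There are real zonal functions $b\in\mathcal H_q$ and $Y,R\in C^\infty(S)$ such that $Yb=1+R$, the function $R$ is orthogonal to all harmonics of degree at most $K$, and*
$$\|b\|_\infty\lesssim1,\qquad\|Y\|_2\le CK^{d/2},\qquad\|R\|_2\le CK^{-d/2}.$$
*Each $C^j$ norm of $Y$ is bounded by a power of $l$ depending only on $j,N,d$.*

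*Proof.* Let $b(\vartheta)$ be a zonal harmonic of degree $q$, where $\vartheta\in[0,\pi]$ is the polar angle. Put $\Lambda=q(q+d-2)$ and $e=b^2+b'^2/\Lambda$. The equation for $b$ gives
$$e'=-2(d-2)\cot\vartheta\;b'^2/\Lambda .$$
Normalize by $e(\pi/2)=1$. Then $1\le e\le(\sin\vartheta)^{-2(d-2)}$. Together with Bernstein's inequality $\|b'\|_\infty\le q\|b\|_\infty$, this gives $\|b\|_\infty\lesssim1$.

The function $b$ has at most $q$ intervals of monotonicity, and $|b'|\ge q/2$ wherever $|b|\le1/2$. Hence
$$\operatorname{vol}\{|b|\le t\}\le Ct\qquad(t>0).\tag{1}$$

Let $\zeta=\zeta_0(K^db)$, where $\zeta_0\in C_c^\infty(-1,1)$, $0\le\zeta_0\le1$, and $\zeta_0=1$ on $[-\frac12,\frac12]$. Let $\Pi$ be the projection onto degrees at most $K$. Its kernel is $O(K^{d-1})$. By (1), the map $P\mapsto\Pi(\zeta P)$ has norm $O(K^{-1})$ on $L^\infty$. So $P=1+\Pi(\zeta P)$ has a real zonal solution with $\|P\|_\infty\le2$. Set
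$$Y=(1-\zeta)P/b,\qquad R=-(1-\Pi)(\zeta P).$$
Then $Yb=1+R$. The $L^2$ bounds follow from (1). The derivative bounds follow from Bernstein's inequality for $b$ and $P$. ∎

Choose a real $w_0\in C_c^\infty(0,1)$ with $\int w_0=1$ and $\int t^jw_0\,dt=0$ for $1\le j\le p$. Define
$$w(x)=\tau^{-1}w_0\big((x-x_0)/\tau\big),\qquad W(x,\omega)=\eta\,w(x)Y(\omega).$$
Thus $W$ is supported in the layer $x_0<x<x_0+\tau$.

Let $\chi_1,\chi_2$ be smooth nondecreasing functions of $|x|$, obtained by rescaling a fixed step function. The first rises from $0$ to $1$ on $[x_0-2h,x_0-h]$, and the second does so on $[x_0+\delta,x_0+2\delta]$. Put
$$\chi=n\big(\mu^2\chi_1+(1-\mu^2)\chi_2\big),\qquad L(s)=L_n+W-s\chi\quad(0\le s\le1).$$

Fix $a\ge10dN$ so large that $W$ and $\mu^2\chi_1$ have $C^{\sigma+d}$ norms at most $1$ for large $l$. This choice does not depend on $p$.

We will separate variables. Suppose $L(s)u=0$, and let $f\in\mathcal H_k$ have norm one. Wherever the coefficients depend only on $x$, the mode
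$$y(x)=(\cos x)^{(d-1)/2}\int_Su(x,\omega)f(\omega)\,d\omega$$
satisfies
$$y''=Q_ky,\qquad Q_k=\frac{(k+\frac{d-2}2)^2-\frac14}{\cos^2x}-\lambda n+O(1).\tag{2}$$
The $O(1)$ term is real, is independent of $k$, and has bounded derivative. In particular, (2) holds on $[-T,x_0]$.

### 2.3. The layer is a mirror

**Lemma 7.** *Suppose $L(s)u=0$ in $Z$ and $\int_Z\chi|u|^2\le1$. For every unit vector $f\in\mathcal H_k$ with $k\le k_0$,*
$$\Big|\int_Su(x_0,\omega)f(\omega)\,d\omega\Big|\lesssim l^{-N}.$$

*Proof.* **Step 1: a resonant test function.** The product $bf$ has the form $\sum F_j$, with $F_j\in\mathcal H_j$ and $l-2k_0\le j\le l$. For each such $j$ there is an even or odd function $\phi_j(x)$ such that $\phi_jF_j$ is a spherical harmonic of degree $l$ on $S^d$.

The function $y=\phi_j\cos^{(d-1)/2}x$ tends to $0$ at $\pi/2$ and solves (2) for the round sphere. By the choice of $\varepsilon$, we have $Q_j\ge cl^2$ on $[r_0/2,\pi/2)$. So $y$ has no zeros there, and $z=-y'/y$ is positive. The equation $z'=z^2-Q_j$ then forces $cl\le z\le Cl$ on $[r_0/2,r_0]$. Otherwise $z$ would vanish or blow up within distance $O(h)$.

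Normalize by $\phi_j(x_0)=1$ and put $\Phi=\sum\phi_jF_j$. Then $-\Delta\Phi=\lambda\Phi$ and $\Phi(x_0,\cdot)=bf$. For each fixed $i$,
$$|\nabla^i\Phi|\lesssim l^ie^{-cl(|x|-x_0)}\qquad(x_0-2h\le|x|\le r).\tag{3}$$

Let $\beta(x)$ be a cutoff equal to $1$ for $|x|\le x_0+2\delta$ and to $0$ for $|x|\ge x_0+3\delta$. Testing the equation against $\beta\Phi$ gives
$$\int Wu\Phi=s\int\chi u\beta\Phi+\int u\,[\Delta,\beta]\Phi .$$
By (3), $\|\chi^{1/2}\beta\Phi\|_2\lesssim\mu$. The commutator term is exponentially small, since it is supported where $\chi=1$. Put $\tilde\Phi=(\cos x/\cos x_0)^{d-1}\Phi$ and divide by $\eta$:
$$\Big|\iint wY\tilde\Phi u\,dx\,d\omega\Big|\lesssim l^{-N}.$$
It therefore suffices to prove $|\ell(u)|\lesssim l^{-N}$, where
$$\ell(v)=\iint wY\tilde\Phi v\,dx\,d\omega-\int_Sf\,v(x_0,\cdot)\,d\omega .$$
Since $Ybf=f+Rf$,
$$\ell(v)=\iint wY\big[\tilde\Phi v-(\tilde\Phi v)|_{x=x_0}\big]dx\,d\omega+\int_SRf\,v(x_0,\cdot)\,d\omega .\tag{4}$$

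**Step 2: eliminating the non-resonant part.** On $\mathcal N=\{|x-x_0|<h\}$ we have $\chi=\mu^2$, so $\|u\|_{L^2(\mathcal N)}\le\mu^{-1}$. As $|W|\le1$, interior elliptic estimates at scale $h$ give $|u|\lesssim\mu^{-1}$ on the layer.

The lowest Dirichlet eigenvalue of $\mathcal N$ is $(\pi^2/4+o(1))l^2>2\lambda$. Hence the problem
$$(-\Delta-\lambda-s\mu^2)u_1=-Wu,\qquad u_1\in H_0^1(\mathcal N),$$
is coercive. Using $\|w\|_1\le C$ and $\sup_x\|v(x,\cdot)\|_2\le C\|\nabla v\|_2$ on $H^1_0(\mathcal N)$, we obtain
$$\|u_1\|_{H^1}\lesssim\eta\mu^{-1}\|Y\|_2\lesssim l^NK^{d/2}.$$

Take $v=u_1$ in (4). On the layer, $\|u_1(x,\cdot)-u_1(x_0,\cdot)\|_2\le C\tau^{1/2}\|u_1\|_{H^1}$. For the last term of (4), use the trace theorem and $\|R\|_{H^{-1/2}}\le K^{-1/2}\|R\|_2$. This gives
$$|\ell(u_1)|\lesssim\big(\tau^{1/2}\|Y\|_2+K^{-1/2}\|R\|_2\big)\|u_1\|_{H^1}\lesssim l^N(K^{-d}+K^{-1/2})\lesssim l^{-N}.$$

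The difference $u_0=u-u_1$ solves $(-\Delta-\lambda-s\mu^2)u_0=0$ in $\mathcal N$, and $\|u_0\|_2\lesssim\mu^{-1}$. So $|\nabla^iu_0|\lesssim l^i\mu^{-1}$ on the layer, for every fixed $i$. In (4), use Taylor's formula and the vanishing moments for the first term. Use the orthogonality of $R$ for the second. Then
$$|\ell(u_0)|\lesssim\mu^{-1}\big((l\tau)^pK^{d/2}+(l/K)^p\big).$$
Fix $p$ so large that the right side is at most $l^{-N}$. ∎

For a solution of $L(s)u=0$ in $Z$, the flux
$$J(u)=\cos^{d-1}x\;\operatorname{Im}\int_S\bar u\,\partial_xu\,d\omega$$
does not depend on $x$.

**Lemma 8.** *If $N=N(d)$ is large enough, then $|J(u)|\le l^{-d-2}\int_Z\chi|u|^2$.*

*Proof.* By homogeneity, assume $\int_Z\chi|u|^2\le1$. The flux is the sum, over an orthonormal basis of harmonics, of $J_y=\operatorname{Im}(\bar yy')$. Each $J_y$ is constant on $[-T,x_0]$.

Let $k\le k_0$. On $[-1,x_0]$ we have $-Cl^2\le Q_k\le-cl^2$ and $|Q_k'|\le Cl^2$. So $|y'|^2-Q_k|y|^2$ varies there by at most a bounded factor. On $[-1,-\frac12]$ we have $\chi\ge\frac12$, hence $\|y\|_2\le2$ on that interval. By (2), $|y|+|y'|\lesssim1$ there. Therefore $|y'(x_0)|\lesssim1$, and Lemma 7 gives $|J_y|\lesssim l^{-N}$. There are $O(l^{d-1})$ such modes.

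Let $k>k_0$. On $I=[-T,-T_1]$ we have $Q_k\ge k^2$. The function $F=|y|^2+|J_y|/k$ satisfies
$$F''=2|y'|^2+2Q_k|y|^2\ge k^2F.$$
If $x_*$ is the midpoint of $I$, it follows that
$$F(x_*+t)+F(x_*-t)\ge2k^{-1}|J_y|\cosh kt .$$
Integration gives $|J_y|\le Ce^{-ck}\int_I|y|^2$. These modes contribute $O(e^{-cl})$ in total.

Thus $|J(u)|\lesssim l^{-N}$, with an implied exponent independent of $N$. Choose $N$ accordingly. ∎

### 2.4. A stable gap

Put $\varrho=\exp\big(-6r_0l\,(x_0-|x|)_+\big)$, with $\varrho=1$ outside the zones. Call a real smooth function $E$ *negligible* if $|E|\le e^{-\sqrt l}\varrho$.

**Lemma 9.** *If $E$ is negligible and $(L(s)+E)u=0$ in $Z$, then*
$$\int_Z\varrho|u|^2\lesssim\mu^{-2}\int_Z\chi|u|^2 .$$

*Proof.* We have $\chi\ge\mu^2/2$ for $|x|\ge x_0-h$, so it is enough to consider $|x|\le x_0$. There each mode satisfies $y''=Q_ky+e$, where $e$ is the corresponding mode of $Eu$. Let $I=\{x_0-h\le|x|\le x_0\}$. We claim that, uniformly in $k$,
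$$\|\varrho^{1/2}y\|_2\lesssim\|y\|_{L^2(I)}+\|e\|_2 .\tag{5}$$

If $k\le(1+r_0^2)l$, then $Q_k\le\gamma^2$ with $\gamma=3r_0l$. The energy $\mathcal E=|y'|^2+(2\gamma^2-Q_k)|y|^2$ satisfies
$$|\mathcal E'|\le(2\gamma+C)\mathcal E+2|e|\sqrt{\mathcal E}.$$
By the equation, each component of $I$ contains a point where $\sqrt{\mathcal E}\lesssim\|y\|_{L^2(I)}+\|e\|_2$. Gronwall's inequality, applied from these points towards $x=0$, proves (5).

If $k>(1+r_0^2)l$, then $Q_k\ge cl^2$. Multiply the equation by $\zeta^2\bar y$, where $\zeta$ is a cutoff that falls from $1$ to $0$ across $I$. Integration by parts proves (5).

Now square (5) and sum over the modes. The term $\|Eu\|_2\le e^{-\sqrt l}\|\varrho^{1/2}u\|_2$ is absorbed. ∎

**Lemma 10.** *There is $s_0\in[0,1]$ such that $L(s_0)+E$ is invertible on $M$ for every twist $U$ and every negligible $E$.*

*Proof.* By Lemma 9, every nonzero kernel element considered below has $\int\chi|u|^2>0$. In particular, eigenvalues of the untwisted scalar operator $L(s)$ cross zero strictly downwards as $s$ increases. Weyl's bound shows that there are $O(l^d)$ crossings in $[0,1]$. Put $\kappa=l^{-d-1}$. Choose $s_0$ so that $[s_0-2\kappa,s_0+2\kappa]\subset[0,1]$ contains no crossing.

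Write $U_j=e^{iB_j}$ with $B_j$ Hermitian and $\|B_j\|\le\pi$. Define $\mathcal L(t,s)$ for $0\le t\le2$ as follows.

* For $t\le1$, it is $L(s)$ with twist $(e^{itB_j})$.
* For $t\ge1$, it is $L(s)+(t-1)E$ with twist $U$.

To fix the form domain, replace the twist in the $j$th zone by the connection $\mathrm d+itB_j\,\mathrm d\vartheta$, where $\vartheta(x)$ is a smooth step from $0$ to $1$.

Let $0\ne u\in\ker\mathcal L(t,s)$. For $t\le1$, diagonalize $B_j$ and remove the connection inside the $j$th zone. The components $u_{j\alpha}$ are then scalar solutions there. The $t$-derivative of the quadratic form at $u$ is $2\sum b_{j\alpha}J(u_{j\alpha})$, where $b_{j\alpha}$ are the eigenvalues of $B_j$. For $t\ge1$, the derivative is $\int E|u|^2$. In both cases, Lemmas 8 and 9 give
$$|\langle\partial_t\mathcal L\,u,u\rangle|<\kappa\int\chi|u|^2=-\kappa\langle\partial_s\mathcal L\,u,u\rangle .$$

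Follow the straight segment from $(0,s_0-2\kappa)$ to $(2,s_0)$, and then the segment from $(2,s_0)$ to $(0,s_0+2\kappa)$. The family is piecewise analytic, and its derivative is negative definite on the kernel. So eigenvalues cross zero only strictly downwards. Let $\nu_<$ and $\nu_\le$ count negative and nonpositive eigenvalues. Then
$$\nu_\le(0,s_0-2\kappa)\le\nu_<(2,s_0)\le\nu_\le(2,s_0)\le\nu_<(0,s_0+2\kappa).$$
The outer terms are equal by the choice of $s_0$. Hence $\mathcal L(2,s_0)$ has no kernel. ∎

### 2.5. Realizing the perturbation by a metric

Put $V=W-s_0\chi$. We construct an $r'$-admissible $n'$ with $\|n'-n\|_{C^\sigma}=O(l^{-2})$ and
$$L_{n'}=L_n+V+E_0,\qquad|E_0|\le e^{-cl}\varrho .\tag{6}$$
This proves Proposition 5. Indeed, $E_0+(\lambda-\lambda')n'$ is negligible for all $\lambda'$ close enough to $\lambda$, so Lemma 10 applies.

If $d=2$, take $n'=n-V/\lambda$ and $E_0=0$.

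Let $d\ge3$ and $\nu=(d+2)/(d-2)$. Note that $V=0$ for $|x|\le x_0-2h$, and $V=-s_0$ for $x_0+2\delta\le|x|\le r$. Define $V^\pm$ on the round sphere $S^d$ to equal $V$ for $0\le\pm x\le r$, extended by the constants $0$ and $-s_0$. We solve
$$\frac{\Delta\psi^\pm}{\psi^\pm}-\lambda\big((\psi^\pm)^{\nu-1}-1\big)=V^\pm .\tag{7}$$
With $\psi^\pm=1+F$, this reads
$$F=-\big(-\Delta+(\nu-1)\lambda\big)^{-1}\Big[V^\pm(1+F)+\lambda\big((1+F)^\nu-1-\nu F\big)\Big].$$
The functions $V^\pm$ are bounded in the algebra $H^{\sigma+d}(S^d)$, and the resolvent has norm $O(\lambda^{-1})$ there. So the right side is a contraction on a ball of radius $C/\lambda$. The solution is smooth by elliptic regularity. By uniqueness, $\psi^-$ depends only on $x$.

The constant solutions of (7) for the values $0$ and $-s_0$ are $1$ and $\psi_\infty=(1+s_0/\lambda)^{(d-2)/4}$. Suppose $V^\pm$ equals one of these values for $x$ in an interval $I\subset[-1,1]$. The difference $D$ between $\psi^\pm$ and the corresponding constant then satisfies
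$$\Delta D=\Big(\frac{4\lambda}{d-2}+O(1)\Big)D .$$
The maximum principle with barriers $e^{\pm lx/\sqrt d}$, followed by interior estimates, gives
$$|D|+|\nabla D|+|\Delta D|\lesssim e^{-l\operatorname{dist}(x,\partial I)/\sqrt d}\qquad\text{if }\operatorname{dist}(x,\partial I)\ge h.\tag{8}$$

Using fixed cutoffs in $x$, interpolate to obtain a function $\tilde\psi$ equal to

* $1$ for $|x|\le x_0-2\delta$,
* $\psi^\pm$ for $x_0-\delta\le\pm x\le x_0+3\delta$,
* $\psi_\infty$ for $|x|\ge x_0+4\delta$.

Set $n'=n\tilde\psi^{4/(d-2)}$. For $|x|\ge x_0+4\delta$ we have exactly $L_{n'}=L_n-s_0n=L_n+V$. So the error $E_0$ is supported in the interpolation regions. There (8) gives (6), because $1/\sqrt d>6r_0$. Admissibility and the $C^\sigma$ bound follow from the construction. This completes the proofs of Proposition 5 and Theorem 1. ∎

### 2.6. Proof of Corollary 2

The substitution $\sin x=\tanh t$ identifies the half-zone $[-T,T]\times[0,\pi]$ conformally with a Euclidean rectangle. Take the obstacles to be rounded squares that almost fill their cells. The horizontal and vertical channels between them then contain rectangles of this shape, with their long sides on $\partial\Omega$. Choose a smooth periodic metric $g_0=\epsilon_0|dx|^2$ that makes these two rectangles isometric to half-zones.

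Repeat the proof on $\overline\Omega/\mathbb Z^2$. All perturbations are even in the angular variable. A Dirichlet or Neumann solution in a half-zone therefore extends, by odd or even reflection, to a solution in $Z$. Thus Lemmas 7–9 apply, and the proof of Lemma 10 and the iteration are unchanged. Scalar twists are exactly the Floquet conditions. Take $\epsilon=n_\infty\epsilon_0$. ∎

## 3. Proof of Theorem 3

**Condition (G) near a flat metric.** We use the smooth KAM theorem [Sa] in the following form. Fix a flat torus and a Diophantine vector $X$. For every smooth metric sufficiently close to the flat one in $C^\infty$, there is a smooth diffeomorphism of the torus after which all curves $t\mapsto x+tX$ are geodesics.

In these coordinates $|X|_g$ is constant along dense orbits, so we may normalize it to $1$. The form $g(X,\cdot)$ is then invariant under the linear flow, hence has constant coefficients. Choose linear coordinates with $dx_1=g(X,\cdot)$ and $Xx_2=0$. This gives (G).

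Now assume (G). Conjugation by the square root of the density turns $H$ into
$$D_1^2+B,\qquad B=D_2GD_2+V,\qquad D_j=-i\partial_j,$$
with $V$ smooth, real and periodic. Let $H(\xi)$ be the Bloch fibre. It acts on periodic functions, with $D$ replaced by $D+\xi$. A bar over a coefficient denotes its mean.

We show that $\rho^2$ is in the spectrum for every large $\rho$. As in the work of Skriganov and Veliev (see [Pa]), we do this by finding an isolated simple Bloch eigenvalue. Put $R=\rho^{1/(4\nu+16)}$.

**Step 1: the gauge transform.** Put $\varepsilon=1/(2\xi_1)$. Then
$$H(\xi)=\xi_1^2+\varepsilon^{-1}D_1+Q,\qquad Q=D_1^2+(D_2+\xi_2)G(D_2+\xi_2)+V .$$
Set $a_0=1$. Recursively, let $f_j$ be the mean of $Qa_j$, and let $a_{j+1}$ be the mean-zero solution of
$$D_1a_{j+1}=-Qa_j+\sum_{i=0}^jf_ia_{j-i}.$$
By (G), the $a_j$ are smooth. As functions of $\xi_2$, $a_j$ and $f_j$ are polynomials of degrees at most $2j$ and $2j+2$. Define
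$$v_\xi=\sum_{j\le40}\varepsilon^ja_j,\qquad f(\xi)=\xi_1^2+\sum_{j<40}\varepsilon^jf_j .$$
For fixed $\xi_2$ we have $(H(\xi)-f(\xi))v_\xi=O(\varepsilon^{40})$. Self-adjointness therefore makes the coefficients of $f$ real.

For $|\xi_1|\ge\rho/2$ and $|\xi_2|\le2R$,
$$\|(H(\xi)-f(\xi))v_\xi\|\le\rho^{-20},\qquad v_\xi=1+O(R^2/\rho)\ \text{ in every }C^j .\tag{9}$$
In the same region $f=\xi_1^2+\bar G\xi_2^2+\bar V+O(R^4/\rho)$, and the remainder bound also holds for derivatives.

**Step 2: choosing the quasimomentum.** For $0\le t\le1$, solve $f(\sigma(t),t)=\rho^2$ near $\sigma=\rho$, and put $\xi(t)=(\sigma(t),t)$. Then
$$\sigma-\rho=O(\rho^{-1}),\qquad\sigma'=O(\rho^{-1}),\qquad\rho\sigma''=-\bar G+o(1).$$
Let $H_\pm(t)$ be the compression of $H(\xi(t))$ to the Fourier modes $\theta\in\Gamma^*$ with $\pm\theta_2>R/4$. We claim that some $t$ satisfies both of the following:

(a) $|f(\xi(t)+\theta)-\rho^2|\ge\rho^{-3}$ whenever $|\theta_1+2\rho|\le2$ and $|\theta_2|\le R$;

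(b) $\operatorname{dist}(\rho^2,\operatorname{spec}H_\pm(t))\ge\rho^{-3}$.

For each of the $O(R)$ vectors in (a), the second derivative of $f(\xi(t)+\theta)$ is $4\bar G+o(1)$. So (a) fails on a set of measure $O(R\rho^{-3/2})$.

For (b), put $P=D_2+t$. The derivative of the quadratic form is
$$2\operatorname{Re}\langle GPu,u\rangle+2\sigma'\langle(D_1+\sigma)u,u\rangle .$$
On the two half-spaces, the first term equals $\pm2\langle G|P|^{1/2}u,|P|^{1/2}u\rangle+O(\|u\|^2)$. This follows from Schur's test and $(\sqrt x-\sqrt y)^2\le|x-y|$. On unit eigenvectors with eigenvalue at most $2\rho^2$, the second term is $O(1)$.

Thus, while an ordered eigenvalue of $H_\pm(t)$ is below $2\rho^2$, it moves in a fixed direction with speed at least $1$. Only $O(\rho^2)$ eigenvalues ever enter this range. So (b) fails on a set of measure $O(\rho^{-1})$. Fix a good $t$, and write $\xi=\xi(t)$.

**Step 3: $H(\xi)$ has at most one eigenvalue, with multiplicity, within $\rho^{-10}$ of $\rho^2$.** Suppose otherwise. Then there is a unit vector $u\perp v_\xi$ with $\|(H(\xi)-\rho^2)u\|\le\rho^{-10}$.

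Let $m(r)$ be the norm of the part of $u$ with $|\theta_2|\le r$. For every $j$, the matrix of $B$ in this fibre satisfies
$$|B_{\theta\theta'}|\le C_j\big(1+\min(|\theta_2|,|\theta_2'|)\big)^2(1+|\theta-\theta'|)^{-j}.\tag{10}$$

Fix a small $c_1>0$. Call a point $\theta$ of the strip $|\theta_2|\le R$ *resonant* if $\big||\sigma+\theta_1|-\rho\big|<c_1R^{-\nu}$. By (G), the resonant points are $0$ and at most one further point $\theta^-$, which satisfies $|\theta_1^-+2\rho|\le2$.

At the non-resonant points of the strip, divide the eigenvalue equation by $(\sigma+\theta_1)^2-\rho^2$. This has modulus at least $c_1\rho R^{-\nu}$. Then use (10).

At the resonant points, use (9) together with
$$\langle u,v_\xi\rangle=0,\qquad\langle u,e^{i\theta^-\cdot x}v_{\xi+\theta^-}\rangle=O(\rho^{-7}).$$
The second relation follows from (9) and (a). Since $R^{\nu+2}/\rho\le\rho^{-3/4}$, the two cases together give
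$$m(r)\le\rho^{-1/2}\,m(r+\sqrt R)+O(\rho^{-7})\qquad(0\le r\le R).$$
Fourteen iterations yield $m(R/4)=O(\rho^{-7})$.

Let $u_\pm$ be the parts of $u$ with $\pm\theta_2>R/4$. By (10), $\|(H_\pm-\rho^2)u_\pm\|\le\rho^{-6}$. By (b), $\|u_\pm\|\le\rho^{-3}$. This contradicts $\|u\|=1$.

**Step 4: crossing the level.** Put $\xi^\pm=\xi\pm(\rho^{-12},0)$. By (9), $H(\xi^\pm)$ has an eigenvalue $\rho^2\pm(2+o(1))\rho^{-11}$. Band functions at this height have Lipschitz constant $O(\rho)$. By Step 3, these two eigenvalues therefore belong to the same band. That band contains $\rho^2$. ∎

## 4. Proof of Theorem 4

We combine a chirped Bragg mirror with the idea of adding thin one-dimensional spectra, used in [DFG]. It suffices to find $a$ such that the bands $I_j$ of $-\partial_xa\partial_x$ satisfy $\sum|I_j|<\infty$. Indeed, the planar spectrum is $\bigcup_{i,j}(I_i+I_j)$, and only $O(\sqrt\lambda)$ of the bands $I_j$ meet $[0,\lambda]$.

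Put
$$q_j=j^{1/\alpha},\qquad\kappa_j=2(q_{j+1}-q_j),\qquad m_j=\lceil q_j^{1/2}\rceil .$$
Then $\kappa_j/q_j\asymp q_j^{-\alpha}$ and $\sum m_j/q_j<\infty$. For all large $j$, place disjoint intervals $[t_j,t_j+\pi m_j/q_j]$ in $(0,1)$. On the $j$th interval set
$$\phi(t)=\frac{\kappa_j}{q_j}\sin\big(2q_j(t-t_j)\big).$$
Set $\phi=0$ elsewhere in $[0,1]$, and extend periodically. The pieces vanish at their endpoints and have uniformly bounded $C^\alpha$ seminorms. Hence $\phi\in C^\alpha$.

Define $x$ by $dx=e^{2\phi}dt$, and put $a=e^{4\phi}$. A final dilation makes the period equal to $1$. The operator is $-e^{-2\phi}\partial_te^{2\phi}\partial_t$.

For a solution $u$ at energy $k^2$, put $v=(v_1,v_2)=e^\phi(u,u'/k)$. For large $k$, choose $j$ with $q_j\le k<q_{j+1}$, and translate $t_j$ to $0$. For real $u$, the function $z=e^{iq_jt}(v_1+iv_2)$ satisfies, on the $j$th interval,
$$z'=-i(k-q_j)z+\kappa_j(1+e^{4iq_jt})\bar z .$$
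The transfer matrix over one period $\pi/q_j$ is
$$I+\frac{\pi}{q_j}\mathcal A+O(\kappa_j^2/q_j^2),\qquad\mathcal Az=-i(k-q_j)z+\kappa_j\bar z .$$
The real-linear map $\mathcal A$ has norm at most $2\kappa_j$. Its eigenvalues are $\pm\sqrt{\kappa_j^2-(k-q_j)^2}$, and $|k-q_j|\le\kappa_j/2$. So this transfer matrix has an eigenvalue of modulus at least $1+\kappa_j/q_j$. Consequently, the transfer matrix $\mathcal T\in SL_2(\mathbb R)$ of $v$ across the whole interval satisfies
$$\|\mathcal T\|\ge\exp(ck^{1/2-\alpha}).$$

Now let $u$ be a normalized Bloch eigenfunction. The equation gives $\sup|v|\le Ck$. Passing to the singular basis of $\mathcal T$ shows that
$$|\operatorname{Im}(\bar v_1v_2)|\le\frac{|v|\,|\mathcal Tv|}{\|\mathcal T\|}\le Ck^2\exp(-ck^{1/2-\alpha}).$$
The derivative of the eigenvalue with respect to the quasimomentum has modulus $2k|\operatorname{Im}(\bar v_1v_2)|$. Since $k\asymp n$ on the $n$th band, the band lengths are summable. ∎
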